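\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{subsection}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\End}{{\rm End}}
\newcommand{\Hom}{{\rm Hom}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title{Deligne's conjecture in families of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67; Secondary 11F75, 11F80, 14D07}

\begin{abstract}
We prove that Deligne's conjecture on critical values, taken up to algebraic factors, propagates along algebraic families. In a connected family of regular conjugate self-dual motives over a CM field with at least two critical integers, the conjecture at a critical integer right of the centre holds for the fibres at all totally real points as soon as it holds for one of them. No automorphy is assumed, and the periods are the geometric ones. In particular the conjecture holds for those fibres of any such family that passes through a Fermat motive.
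\end{abstract}

\maketitle

\section{Introduction and motivation}

\subsection{A classical example}
For $a,b\in\C^\times$ write $a\sim b$ if $a/b$ is algebraic. Let $f$ be a newform of weight $k\ge4$, and let $E_t$ be a family of elliptic curves over $\Q$. For an integer $m$ with $k/2+1\le m\le k-1$, a theorem of Shimura \cite{Sh}, together with the modularity of $E_t$, expresses $L(m,f\times E_t)$ up to $\sim$ as a power of $\pi$ times the Petersson norm of $f$. Hence
\begin{equation}\label{eq:classical}
L(m,f\times E_s)\ \sim\ L(m,f\times E_t)
\end{equation}
for all rational $s$ and $t$ giving smooth fibres, although the two Euler products have different conductors and unrelated local factors.

\subsection{A generalization}
Our main theorem says that (\ref{eq:classical}) is a general feature of motives with more than one critical integer.

Let $K$ be a CM field with maximal totally real subfield $F$, and let $S_0/F$ be a smooth geometrically connected variety. Let $\M$ be a family of pure motives of weight $w$ over $S=S_0\otimes_FK$, with coefficients in a number field $E\subset\C$ (see \S\ref{sec:families}). We call $\M$ \emph{regular} if its Hodge numbers are at most $1$. We call it \emph{conjugate self-dual} if algebraic correspondences induce a perfect pairing $\M\otimes\M^c\to E(-w)$, where $c$ generates ${\rm Gal}(K/F)$. A \emph{totally real point} is a point $s\in S_0(k)$ with $k$ a totally real number field. Its fibre $M_s$ is a motive over $kK$, and we put $\deg s=[k:F]$.

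\begin{theorem}\label{thm:main}
Let $\M$ be a regular conjugate self-dual family whose fibres have at least two critical integers. Let $m\ge w/2+1$ be a critical integer. There are $\Lambda,P\in\C^\times$ such that, for every totally real point $s$,
\[
L(m,M_s)\ \sim\ \Lambda^{\deg s}\qquad\text{and}\qquad c^+(M_s(m))\ \sim\ P^{\deg s}.
\]
Consequently, if Deligne's relation $L(m,M_s)\sim c^+(M_s(m))$ holds at one totally real point, then it holds at all of them.
\end{theorem}

Such an $m$ always exists. Blasius \cite{Bl} proved the conjecture of \cite{De79} for Hecke characters of CM fields, and so we obtain:

\begin{corollary}\label{cor:cm}
Suppose in addition that the fibre at one totally real point is a direct sum of motives of algebraic Hecke characters. Then $L(m,M_s)\sim c^+(M_s(m))$ at every totally real point $s$.
\end{corollary}

Examples of arbitrarily large rank, coming from hypersurfaces, are given in \S\ref{sec:comments}.

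\subsection{Motivic interpretation}
Automorphic methods express critical values through automorphic periods. To compare these with the periods of a given variety one ordinarily needs the Tate conjecture. Theorem~\ref{thm:main} removes the need for that comparison at all fibres but one. It is an analogue, for critical values, of Deligne's Principle B for Hodge classes \cite[I.2]{DMOS}.

The proof has three parts.
\begin{enumerate}
\item Two critical integers force a gap in the Hodge filtration, and Griffiths transversality makes the step at the gap horizontal. In \S\ref{sec:periods} we deduce that $c^+c^-$ is constant in the family. We also show that $c^+/c^-$ varies only by the rule that Bhagwat and Raghuram \cite{BR} found for tensor products. This part needs neither regularity nor self-duality.
\item In \S\ref{sec:RS} we show that a critical value of $L(z,\sigma\times\tau^\vee)$ is independent of $\tau$ when the weights of $\tau$ lie in a single gap of the weights of $\sigma$. The tool is a modular symbol for $\GL_n\times\GL_{n-1}$ in which \emph{both} classes are Eisenstein.
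\item In \S\ref{sec:proof} we factor the Galois representations of the fibres into constant and moving parts, prove that the factors are potentially automorphic, and apply (2).
\end{enumerate}

The use of a determinant with finite monodromy in (1) goes back to Gross \cite{Gr}. The closest earlier work to (2) is Chen's theorem on cross ratios of Rankin--Selberg values \cite{Ch}. From it we take the idea of reading the wanted value off the Whittaker coefficient of an Eisenstein class, which builds on Mahnkopf \cite{Ma}, Raghuram \cite{Ra} and Grobner--Lin \cite{GrL}. Related results are those of Harder--Raghuram \cite{HR} on successive critical values, and of Grobner--Harris--Lin \cite{GHL} on motives in unitary Shimura varieties; see also \cite{Fac}. The theorems of \cite{Ch} and \cite{GHL} assume well-spaced weights or the nonvanishing of auxiliary central values. The moving factor of a family always has \emph{consecutive} weights (Lemma~\ref{lem:interval}), so a different argument is required. We rely on the work of Harris on twists by Hecke characters, which was combined with potential automorphy in \cite{BG}.

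\section{Families, automorphic representations, and results of Harris}

\subsection{Families of motives}\label{sec:families}
We regard $\Qb$ as a subfield of $\C$. The group $\C^\times/\Qb^\times$ is uniquely divisible, so rational powers make sense up to $\sim$.

Let $S$ be a smooth, quasi-projective, geometrically connected variety over a number field $k_0$. A \emph{family} $\M$ of weight $w$ is the summand of $R^wf_*$, for a smooth projective $f:X\to S$, cut out by an $E$-linear combination of relative algebraic correspondences. We extend coefficients to $\Qb$. For each $\iota:k_0\to\C$ there is a local system $\V_\iota$ of $\Qb$-vector spaces on $S_\iota(\C)$. There is also a filtered bundle $\cV_\iota$ with regular connection, defined over $\Qb$. For each $\lambda:\Qb\to\Qb_\ell$ there is a lisse sheaf $\V_\lambda$ on $S$.

We use three facts from \cite[\S\S4.1--4.2]{De71}. The local system $\V_\iota$ is semisimple. Its endomorphism algebra is stable under the Hodge grading of each fibre. Every complex local subsystem has determinant of finite order.

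We say that $\M$ has a \emph{gap} if $|p-q|\ge2$ for every Hodge type $(p,q)$ at every $\iota$. Over a totally imaginary field, $m$ is critical if and only if $\min(p,q)<m\le\max(p,q)$ for all types. In that case a gap is equivalent to the existence of two critical integers.

For $s\in S(k)$, the periods $c^\pm(M_s)$ are those of $R_{k|\Q}M_s$ at the given embedding of $E$. From $L(z,M_s)$ we omit finitely many Euler factors, including the bad ones. For $m\ge w/2+1$ the choice does not matter up to $\sim$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$.

\subsection{Blocks}\label{sec:blocks}
Let $L$ be a CM field with maximal totally real subfield $L^+$, and choose an embedding for each archimedean place. A \emph{block} is an automorphic representation $\tau=\tau^0\otimes\chi$ of some $\GL_b(\A_L)$ with the following properties:
\begin{enumerate}
\item $\tau^0$ is a cohomological isobaric sum of conjugate self-dual cuspidal representations, and $\chi$ is a Hecke character;
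\item each archimedean parameter of $\tau$ is a sum of characters $z^{-p}\bar z^{-q}$ with $p,q\in\Z$.
\end{enumerate}
The pairs $(p,q)$ are the \emph{types} of $\tau$, and the constant $w(\tau)=p+q$ is its weight. Blocks have Galois representations and are essentially tempered at all places \cite{Ca}.

A block, or a Rankin--Selberg product of blocks, is \emph{critical} if each of its types satisfies $p\ge0>q$ or $q\ge0>p$. Automorphic $L$-functions are products over all finite places. If $\sigma\times\tau^\vee$ is critical of weight different from $-1$, then $L(0,\sigma\times\tau^\vee)$ is finite and nonzero. This follows from the nonvanishing theorem of Jacquet--Shalika and Shahidi, and from the functional equation.

We call $\tau$ \emph{definite} if $\tau^0$ can be chosen to be the base change of an automorphic representation of a totally definite unitary group.

\begin{lemma}\label{lem:definite}
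Let $F_1/L^+$ be a totally real quadratic extension over which the cuspidal constituents of a block $\tau$ stay cuspidal. Then $\tau$ is definite over $LF_1$.
\end{lemma}

\begin{proof}
Fix a split hermitian space over $L$ and a Whittaker datum over $L^+$. The real places of $F_1$ come in pairs. Hence there is a totally positive hermitian space over $LF_1$ that is isomorphic to the split one at all finite places. Take the generic member of each finite local packet. Paired real places contribute the same quadratic character of the global component group, so the multiplicity formula \cite{Mok,KMSW} is satisfied.
\end{proof}

The same proof gives a descent with any signatures prescribed at the places of $L^+$.

\subsection{Twists by Hecke characters}
For an algebraic Hecke character $\chi$ let $\delta(\chi,\iota)$ be the period of its motive at $\iota:L\to\C$. Up to $\sim$ it is multiplicative in $\chi$ and depends only on $\chi_\infty$. The following theorem is due to Harris \cite{Ha97,Ha08}, and for general CM fields to Guerberoff and Lin \cite{Gu,GuL}. We state it in the motivic normalization.

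\begin{theorem}\label{thm:harris}
Let $\pi$ be a cuspidal block of rank $n$. There are $P^I(\pi)\in\C^\times$ such that, whenever $\pi\otimes\chi$ is critical of weight at most $-2$,
\[
L(0,\pi\otimes\chi)\ \sim\ P^I(\pi)\prod_\iota\delta(\chi,\iota)^{I_\iota}.
\]
Here $I_\iota$ is the number of negative Hodge--Tate weights of $\pi\otimes\chi$ at $\iota$. If every $I_\iota$ is $0$ or $n$, then $P^I(\pi)\sim\prod_{I_\iota=n}\delta(\omega_\pi,\iota)$, where $\omega_\pi$ is the central character.
\end{theorem}

The references assume that $\pi$ descends to a unitary group of signature $I$. Up to $\sim$ this assumption can be dropped. It holds over a suitable biquadratic extension $L_4$ of $L$ and over its quadratic subextensions $L_1,L_2,L_3$, by the proof of Lemma~\ref{lem:definite}. The square of an $L$-function over $L$ is the product of its base changes to $L_1,L_2,L_3$, divided by its base change to $L_4$.

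We need only two consequences.

\begin{corollary}\label{cor:harris}
Let $\tau$ and $\tau'$ be critical blocks of weight different from $-1$, with $\tau_\infty=\tau'_\infty$. Then $L(0,\tau)\sim L(0,\tau')$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\tau'$ is a twist of $\tau$ by a character of finite order.
\item[(b)] At each place, either all types have $p\ge0$ or all types have $p<0$.
\end{enumerate}
\end{corollary}

\begin{proof}
In weight at most $-2$, apply the theorem to the cuspidal constituents. In weight at least $0$, first use the functional equation, whose $\epsilon$-factor is algebraic.
\end{proof}

\subsection{Potential automorphy}
An $\ell$-adic representation $r$ of $G_L$ is \emph{odd polarized}, with multiplier $\mu:G_{L^+}\to\Qb_\ell^\times$, if the following holds for each complex conjugation $c$. We have $\mu(c)=-1$, and there is a nondegenerate symmetric form with
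\[
B_c(gx,cgc\,y)=\mu(g)B_c(x,y)\qquad(g\in G_L).
\]
We use three known results.
\begin{enumerate}
\item[(A1)] A pure, regular, odd polarized weakly compatible system over $L$ has a meromorphic $L$-function. Over some CM extension of $L$ it is a direct sum of cuspidal automorphic systems, polarized with the same multiplier. The extension can be taken Galois over a given CM subfield over which $L$ is Galois \cite[Theorem 2.1, Corollary 2.2]{PT}.
\item[(A2)] Given finitely many such cuspidal systems, there are infinitely many $\ell$ at which all of them are irreducible, and residually irreducible on $G_{L(\zeta_\ell)}$ \cite[Theorem 1.7]{PT}, \cite[Proposition 5.3.2]{BLGGT}.
\item[(A3)] Let $\ell\ge2(n+1)$ be unramified in $L$. Consider finitely many regular odd polarized representations of dimension at most $n$ that are unramified almost everywhere, potentially diagonalizable above $\ell$, and residually irreducible on $G_{L(\zeta_\ell)}$. They become cuspidal automorphic over a common CM extension \cite[Theorem 4.5.1]{BLGGT}.
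\end{enumerate}
A regular direct sum of polarized automorphic representations with a common multiplier corresponds to a block. Indeed, a twist by an algebraic character normalizes the multiplier \cite[Lemma A.2.5]{BLGGT}.

\section{Period relations in families}\label{sec:periods}

\subsection{}
In this section $k_0$ is any number field and $\M$ is any family with a gap.

\begin{theorem}\label{thm:periods}
There are $D,\Omega_1,\dots,\Omega_r\in\C^\times$ such that, for every finite extension $k/k_0$ and every $s\in S(k)$,
\[
c^+(M_s)\,c^-(M_s)\ \sim\ D^{[k:k_0]},\qquad
\frac{c^+(M_s)}{c^-(M_s)}\ \sim\ \prod_i\Omega_i^{\,t_i(s)}.
\]
The integer $t_i(s)$ is a sum, over real places of $k$, of traces of complex conjugation on an irreducible constituent of the monodromy. The ratio is algebraic if $k$ is totally imaginary, or if all constituents occur with odd multiplicity.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:periods}}
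Put $a=\lceil w/2\rceil$. The gap gives $F^a\cV_\iota=F^{a+1}\cV_\iota$, so this subbundle is horizontal by Griffiths transversality. Let $\cQ_\iota=\cV_\iota/F^a$. Complex conjugation $x\mapsto\bar x$ on points gives $\Qb$-linear isomorphisms $\phi:\V_{\iota,x}\to\V_{\bar\iota,\bar x}$, which exchange $p$ and $q$. Thus
\[
j_x:\V_{\iota,x}\otimes\C\longrightarrow\cQ_{\iota,x}\oplus\cQ_{\bar\iota,\bar x},\qquad y\longmapsto(y,\phi y),
\]
is an isomorphism of local systems on $S_\iota(\C)$.

Choose $N$ such that the $N$th powers of the three determinants have trivial monodromy. The connections are regular, so $(\det\cQ_\iota)^N$ and $(\det\cQ_{\bar\iota})^N$ have horizontal algebraic generators over $\Qb$. With respect to these and a flat generator of $(\det\V_\iota)^N$, the map $(\det j_x)^N$ is constant. Hence at algebraic points $x$ the determinant of $j_x$ in $\Qb$-bases is $\sim D_\iota$, with $D_\iota$ independent of $x$. Clearly $D_\iota\sim D_{\bar\iota}$.

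Up to $\sim$, the period $c^\pm(M_s)$ is a product over the archimedean places of $k$. A complex place above $\iota$ contributes $D_\iota$ to both periods. A real place gives a real point $x$. It contributes the determinant $c_x^\pm$ of $\V_{\iota,x}^\pm\otimes\C\to\cQ_{\iota,x}$, and $c^+_xc^-_x\sim\det j_x$. The first relation follows with $D=\prod_\iota D_\iota$.

Now let $\iota$ be real, and put $A=\End(\V_\iota)$. Let $J$ act by $1$ on the types with $p>q$ and by $-1$ on the others. Both eigenspaces are flat, so $J\in A\otimes\C$. At a real point $J$ anticommutes with $\phi$, and $y\equiv-Jy$ modulo $F^a$. Therefore
\[
c_x^+/c_x^-\ \sim\ \det\big(J:\V^+_{\iota,x}\otimes\C\to\V^-_{\iota,x}\otimes\C\big).
\]
Conjugation by $\phi$ is an automorphism of $A$ that does not depend on $x$. It permutes the simple factors, and we treat each orbit separately.

\smallskip
\noindent\textbf{Case (i):} two factors are exchanged. The corresponding summand of the fibre is $N\oplus\phi N$. In bases of the form $y\pm\phi y$, the determinant is $\det(J|N)=\pm1$.

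\smallskip
\noindent\textbf{Case (ii):} a factor $\End(U)$ is stable. Choose an involution $\phi_U$ of $U$ inducing the automorphism. It anticommutes with $J$, so $\dim U$ is even. The summand is $U\otimes W_x$, where $W$ is an irreducible local system, and $\phi=\phi_U\otimes\phi_{W,x}$. Put $\Omega_U=\det(J:U^+\otimes\C\to U^-\otimes\C)$. As $J^2=1$, the determinant in the opposite direction is $\Omega_U^{-1}$. The summand therefore contributes $\Omega_U^{{\rm Tr}\,\phi_{W,x}}$, which is the tensor product formula of \cite{BR}.

\smallskip
The product over all orbits and all real places gives the second relation. \qed

\section{Period relations for Rankin--Selberg products}\label{sec:RS}

\subsection{}
We work over a CM field $L$. For a product $\Pi\times\Pi'^\vee$, let $(p,q)$ be a type of $\Pi$ and $(p',q')$ a type of $\Pi'$ at the same place. We say that the first is \emph{above} the second if $p\ge p'$ and $q<q'$. We say that it is \emph{below} the second if $p<p'$ and $q\ge q'$.

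\begin{theorem}\label{thm:RS}
Let $\sigma$ be a block, and let $\tau,\tau'$ be definite blocks with $\tau_\infty=\tau'_\infty$. Suppose that:
\begin{enumerate}
\item $w(\sigma)-w(\tau)\le-2$;
\item at each place, the first coordinates of the types of $\sigma$ differ pairwise by at least $2$;
\item at each place, every type of $\sigma$ is either above all types of $\tau$ or below all of them.
\end{enumerate}
Then $L(0,\sigma\times\tau^\vee)\sim L(0,\sigma\times\tau'^\vee)$.
\end{theorem}

\subsection{Periods of Eisenstein classes}
Let $\Pi=\beta_1\boxplus\dots\boxplus\beta_r$ be a sum of blocks, of total rank $n$, with $w(\beta_1)\le\dots\le w(\beta_r)$. Call $\Pi$ \emph{separated} if any two of its $n$ types at the same place satisfy $(p-p')(q-q')<0$. A single block is separated.

Assume that $\Pi$ is separated. Let $I$ be the representation induced from its cuspidal constituents in this order, twisted by $|\det|^{(1-n)/2}$. Its finite components are standard modules, which embed in their Whittaker models. Its archimedean component is irreducible, generic and cohomological for a coefficient system $\cE$. The cohomology of $I_\infty$ is one-dimensional in the lowest degree $b_n=[L^+:\Q]\,n(n-1)/2$. For each archimedean component we fix, once and for all, a generator with values in the Whittaker model. Twists by integral powers of $|\det|$ preserve all the rational structures below, and we suppress them.

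No two cuspidal constituents of $\Pi$ differ by a power of $|\det|$. So the Eisenstein series is holomorphic at $I$, and no residual representation of a Levi subgroup has this cuspidal support. By \cite[Theorems 14 and 18]{Fr} and \cite{FS}, the automorphic forms with this support are the derivatives of these Eisenstein series. Their contribution to $H^{b_n}(X_n,\cE)$ is one copy of $I_f$, represented by the Eisenstein series themselves. Here $X_n$ is the locally symmetric space of $\GL_n/L$ at infinite level.

By strong multiplicity one for isobaric representations, this contribution is a generalized Hecke eigenspace. It is therefore defined over $\Qb$. Call a vector of $I_f$ \emph{algebraic} if its Whittaker function is $\Qb$-valued. Since $\End(I_f)=\C$, there is $p(\Pi)\in\C^\times$ such that the class of every algebraic vector is $p(\Pi)$ times a $\Qb$-rational class.

The next lemma is proved as in the tempered case treated in \cite{GrL}.

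\begin{lemma}\label{lem:eis}
There is $C\in\C^\times$, depending only on the $\beta_{i,\infty}$, such that
\[
p(\Pi)\ \sim\ C\prod_ip(\beta_i)\prod_{i<j}L(1,\beta_i\times\beta_j^\vee).
\]
\end{lemma}

\begin{proof}
Let $P$ be the parabolic subgroup defined by the blocks. Let $\varphi$ be a section induced from $P$ whose values are algebraic vectors of the $\beta_i$. At infinity use the generator that Shapiro's lemma and Kostant's theorem produce from the generators of the $\beta_i$.

By regularity, the only term in the constant term of $E(\varphi)$ along $P$ with the infinitesimal character of the inducing representation is $\varphi$ itself. Restriction to the boundary face of $P$, followed by projection to that Kostant component, is thus injective on our eigenspace. This map is defined over $\Qb$. Hence the class of $E(\varphi)/\prod_ip(\beta_i)$ is $\Qb$-rational.

By Shahidi's formula, the finite Whittaker function of $E(\varphi)$ is a $\Qb$-valued function divided by $\prod_{i<j}L(1,\beta_i\times\beta_j^\vee)$. The constant $C$ compares two archimedean generators. In particular it does not depend on how the $\beta_i$ decompose into cuspidal representations.
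\end{proof}

\subsection{A modular symbol for two Eisenstein classes}
Let $\Pi$ and $\Pi'$ be sums of blocks, of ranks $n$ and $n-1$. We say that they \emph{interlace} if at each place their types can be numbered $x_1,\dots,x_n$ and $y_1,\dots,y_{n-1}$ so that $x_i$ is above $y_i$ and $x_{i+1}$ is below $y_i$. Then $\Pi$ and $\Pi'$ are separated, and $\Pi\times\Pi'^\vee$ is critical. The inequalities are also exactly the branching law for the two coefficient systems.

\begin{proposition}\label{prop:symbol}
If $\Pi$ and $\Pi'$ interlace, then
\[
L(0,\Pi\times\Pi'^\vee)\ \in\ \Qb\cdot C\,p(\Pi)\,p(\Pi'^\vee),
\]
where $C\in\C^\times$ depends only on $\Pi_\infty$ and $\Pi'_\infty$.
\end{proposition}

For cuspidal $\Pi$ this is the usual modular symbol \cite{Ma,Ra}. In general the period integral diverges, and it has been regularized analytically by Ichino and Yamana \cite{IY}. To keep control of rationality we instead choose vectors for which it converges. The device of killing constant terms along the mirabolic subgroup by a local condition is borrowed from the converse theorems of Cogdell and Piatetski-Shapiro.

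\begin{proof}
\textbf{Step 1: two auxiliary places.} Choose distinct unramified places $u,u'$ at which
\begin{equation}\label{eq:places}
L_u(0,\Pi\times\Pi'^\vee)\quad\text{and}\quad L_{u'}(1,\Pi^\vee\times\Pi')\quad\text{are finite.}
\end{equation}
This is possible. A pole requires a Frobenius eigenvalue $1$ on a summand of weight $0$ of the Galois representation of $\Pi\times\Pi'^\vee$, or of its dual twisted by $\varepsilon$. By criticality, such summands have no Hodge--Tate weight $0$. The Zariski closure of the Galois image contains a Hodge--Tate cocharacter, so $\det(1-g)$ is not identically zero on their direct sum. Now apply Chebotarev's theorem.

Let $R\subset\GL_n$ be the mirabolic subgroup, which preserves the hyperplane $\langle e_1,\dots,e_{n-1}\rangle$. Its transpose $R'$ fixes $e_n$. For a smooth representation $Z$ of $R(L_u)\times R'(L_{u'})$, let $Z^\circ\subset Z$ be the bottom step of the Bernstein--Zelevinsky filtration at both places \cite[\S3]{BZ}. The functor $Z\mapsto Z^\circ$ is exact, idempotent and defined over $\Qb$. It kills $Z$ exactly when the Whittaker coinvariants of $Z$, taken at $u$ and $u'$ together, vanish.

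We use the following form of the Bruhat cell argument \cite[\S5]{BZ}.

\smallskip
$(*)$ \emph{Let $T$ be a locally closed, $R(L_u)\times R'(L_{u'})$-stable subset of a flag variety $P(\A_f)\backslash\GL_n(\A_f)$. Suppose that no point of $T$ lies in the open cell at both $u$ and $u'$. Let $\mathcal F$ be induced from a smooth representation of the Levi quotient of $P$. Then $\Gamma_c(T,\mathcal F)^\circ=0$.}
\smallskip

\noindent Indeed, off the open cell the stabilizer of a point contains a subgroup that acts trivially on the stalk, and on which the Whittaker character is nontrivial.

\smallskip
\textbf{Step 2: a relative class.} Let $\overline X$ be the Borel--Serre compactification of $X_n$. Its faces of codimension one are indexed by pairs $(\Lambda,g_f)$ modulo $\GL_n(L)$, where $\Lambda$ is a nonzero proper subspace of $L^n$. Let $B$ be the union of the closed faces for which
\begin{equation}\label{eq:faces}
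g_u^{-1}\Lambda_u\subset\langle e_1,\dots,e_{n-1}\rangle\qquad\text{or}\qquad e_n\in g_{u'}^{-1}\Lambda_{u'}.
\end{equation}
This is a closed subset of the inverse limit over levels, stable under $R(L_u)\times R'(L_{u'})$. Its cohomology is the direct limit of that of its images at finite level.

Stratify $B$ by conjugacy classes of parabolic subgroups $P$. The finite adelic points of the unipotent radical of $P$ act trivially on the cohomology of the face of $P$. Each condition in (\ref{eq:faces}) excludes the open cell at the place concerned. So $(*)$ applies to the compactly supported cohomology of each stratum, and $H^*(B,\cE)^\circ=0$. We obtain an isomorphism, defined over $\Qb$,
\begin{equation}\label{eq:relative}
H^{b_n}(\overline X,B;\cE)^\circ\ \xrightarrow{\ \simeq\ }\ H^{b_n}(X_n,\cE)^\circ.
\end{equation}

At finite level, consider the forms $\omega$ such that $\omega$ and $d\omega$ have moderate growth and decrease rapidly in the direction of each face of $B$. They give a fine resolution of the extension by zero of $\cE$ from $\overline X\smallsetminus B$. This is Borel's argument \cite{Bo81,Bo83}, which is local on $\overline X$. At a point of $B$ one integrates from infinity along the coordinate normal to a face of $B$. At other points one uses the Poincar\'e lemma with moderate growth. The forms of moderate growth that vanish near $B$ give a second such resolution.

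Let $\varphi\in I_f^\circ$. By $(*)$, the constant terms of the corresponding automorphic forms vanish on the faces (\ref{eq:faces}). So the closed form $\omega_\varphi$ decreases rapidly there \cite[I.2.10]{MW} and defines a relative class. This construction is equivariant, so the class lies in the left side of (\ref{eq:relative}). Hence, for algebraic $\varphi$, the \emph{relative} class of $\omega_\varphi/p(\Pi)$ is $\Qb$-rational.

\smallskip
\textbf{Step 3: the pairing.} Let $Y$ be the quotient of $\GL_{n-1}(L)\backslash\GL_{n-1}(\A_L)$ by a maximal compact subgroup at infinity and a small level. Its dimension is $b_n+b_{n-1}$. Map it to $X_n$ by $h\mapsto{\rm diag}(h,1)$.

Let $h$ lie in a Siegel set. Inserting $1$ at the right position among its diagonal entries places ${\rm diag}(h,1)$ in a Siegel set for a flag whose members are $\langle e_1,\dots,e_i\rangle$ or $\langle e_1,\dots,e_i,e_n\rangle$. All these subspaces satisfy (\ref{eq:faces}). So $Y\to\overline X\smallsetminus B$ is proper, and the forms of Step 2 restrict to rapidly decreasing forms on $Y$.

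Let $\omega'$ be the closed form attached to an algebraic vector for $\Pi'^\vee$. It has moderate growth. Write $\omega_\varphi=\omega_0+d\eta$, with $\omega_0$ zero near $B$ and $\eta$ as in Step 2. By Stokes' theorem,
\[
\int_Y\omega_\varphi\wedge\omega'=\int_Y\omega_0\wedge\omega'.
\]
The right side is the pairing of a compactly supported class with an ordinary class. It therefore lies in $\Qb\cdot p(\Pi)p(\Pi'^\vee)$.

\smallskip
\textbf{Step 4: unfolding.} The standard constant terms of $\varphi$ vanish on $R(\A_L)$. So on $R(\A_L)$ it has the Whittaker expansion of a cusp form. Insert $|\det|^z$ in the integral, which is then entire in $z$. Unfolding for large ${\rm Re}\,z$ gives $L(z,\Pi\times\Pi'^\vee)$, times an archimedean factor, times finitely many normalized local integrals \cite{JPSS}.

At $z=0$ the archimedean factor is a constant depending only on $\Pi_\infty$ and $\Pi'_\infty$. It is nonzero by \cite{Sun} in the tempered case, and by \cite{JLS} for all generic cohomological representations. The normalized local integrals are algebraic on algebraic vectors. Away from $u$ and $u'$ they can be made nonzero.

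At $u$, the restrictions to $\GL_{n-1}$ of the Whittaker functions of $I_u^\circ$ are all the Whittaker functions with compact support modulo the unipotent subgroup. So the local integral can be made a nonzero constant, and its normalization is nonzero by (\ref{eq:places}). At $u'$ the same holds for the dual integral, and the local functional equation with (\ref{eq:places}) gives the same conclusion.
\end{proof}

\subsection{An auxiliary central value}
The next lemma uses the restriction argument of Harris and Li \cite{HL}.

\begin{lemma}\label{lem:nonvan}
Let $\tau$ be a definite block of rank $b\ge2$, with types $(p_k,q_k)$ at a given place, $p_1>\dots>p_b$. There is a definite block $\tau_1$ of rank $b-1$, with types $(p_k-1,q_k)$ for $k<b$ at every place, such that $L(0,\tau_1\times\tau^\vee)\ne0$.
\end{lemma}

\begin{proof}
Write $\tau={\rm BC}(\pi)\otimes\chi$, with $\pi$ automorphic on a definite group $G=U(b)$. Let $H=U(b-1)\subset G$. The prescribed types correspond to a constituent $\xi$ of $\pi_\infty|_{H_\infty}$. Let $v$ be a split place and $\rho$ a supercuspidal representation of $H_v$.

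Let $e$ be the product of the projector onto $\xi$ and the Bernstein projector of $\rho$. Since $\pi_v$ is generic, $e\pi\ne0$. The space $e\pi$ is stable under $G(\A^{\infty,v})$, and $G(L^+)G(\A^{\infty,v})$ is dense in $G(\A)$ by weak approximation. So some element of $e\pi$ has nonzero restriction to $H(\A)$.

Therefore $\pi$ has a nonzero period against an automorphic representation $\pi_1$ of $H$ with $\pi_{1,\infty}=\xi$ and $\pi_{1,v}$ supercuspidal. The base change of $\pi_1$ \cite{La} is cuspidal. The Gan--Gross--Prasad conjecture, proved in \cite{BCZ} for isobaric parameters, gives $L(1/2,{\rm BC}(\pi_1)\times{\rm BC}(\pi)^\vee)\neq0$. Take $\tau_1={\rm BC}(\pi_1)\otimes\chi|\cdot|^{1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:RS}}
We use induction on the rank $b$ of $\tau$. The case $b=1$ is Corollary~\ref{cor:harris}(a). Let $b\ge2$.

Add to $\sigma$ two Hecke characters of the same weight, one far above and one far below all the types present, so that it remains a block. By Corollary~\ref{cor:harris}(b), this changes both sides by the same factor. So we may assume that at each place the types of $\tau$ lie between two consecutive types of $\sigma$. Let $a$ be the rank of $\sigma$.

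At each place there remain $a-2$ other pairs of consecutive types of $\sigma$. Choose Hecke characters $\psi_1,\dots,\psi_{a-2}$ of weight $w(\sigma)$ having one type for each such pair, namely $(p-1,q+1)$ if $(p,q)$ is the upper member. Choose $\tau_1$ by Lemma~\ref{lem:nonvan}. By hypotheses (2) and (3),
\[
\Pi=\sigma\boxplus\tau_1\qquad\text{and}\qquad\Pi'=\tau\boxplus\psi_1\boxplus\dots\boxplus\psi_{a-2}
\]
interlace. So do $\tau^\vee$ and $\tau_1^\vee$.

The factors $\sigma\times\tau^\vee$, $\sigma\otimes\psi_j^{-1}$ and $\tau_1\otimes\psi_j^{-1}$ of $\Pi\times\Pi'^\vee$ have weights at most $-2$, equal to $0$, and at least $1$. Their values at $0$ are therefore nonzero, and so is $L(0,\Pi\times\Pi'^\vee)$.

Apply Proposition~\ref{prop:symbol} and Lemma~\ref{lem:eis} to $(\Pi,\Pi')$. Then cancel $L(0,\tau_1\times\tau^\vee)$ against $p(\tau_1)p(\tau^\vee)$, using Proposition~\ref{prop:symbol} for $(\tau^\vee,\tau_1^\vee)$. The result is
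\begin{equation}\label{eq:recursion}
L(0,\sigma\times\tau^\vee)\ \sim\ C'\,L(1,\sigma\times\tau_1^\vee)\prod_j\frac{L(1,\tau^\vee\otimes\psi_j)}{L(0,\tau_1\otimes\psi_j^{-1})},
\end{equation}
where $C'$ depends only on $\sigma$, the $\psi_j$ and $\tau_\infty$.

The same relation holds for $\tau'$, with the same $\psi_j$ and with $\tau'_{1,\infty}=\tau_{1,\infty}$. The two products over $j$ agree up to $\sim$ by Corollary~\ref{cor:harris}(b). Finally, $\sigma$ and the blocks $\tau_1|\cdot|^{-1}$, $\tau'_1|\cdot|^{-1}$ satisfy the hypotheses of the theorem in rank $b-1$. So $L(1,\sigma\times\tau_1^\vee)\sim L(1,\sigma\times\tau_1'^\vee)$, and (\ref{eq:recursion}) completes the induction. \qed

\section{Critical values in families}\label{sec:proof}

In this section $\M$ and $m$ are as in Theorem~\ref{thm:main}, and $n$ is the rank of $\M$. Fix totally real points $s$ and $t$, and write $V_s,V_t$ for the $\lambda$-adic realizations of their fibres. These belong to pure, regular, weakly compatible systems.

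\subsection{The algebra of horizontal endomorphisms}
Let $A$ be the endomorphism algebra of $\V_\lambda$ on $S_{\Qb}$. It is semisimple, say $A=\prod_i\End(U_i)$. It carries a Galois action compatible with its action on every fibre. As $A$-modules,
\[
V_s=\bigoplus_iU_i\otimes W_{i,s},\qquad V_t=\bigoplus_iU_i\otimes W_{i,t}.
\]
For a complex conjugation $c$, the pairing on $\M$ gives a form $B_c(x,y)=\langle x,cy\rangle$ on $V_s$. It satisfies
\begin{equation}\label{eq:B}
B_c(gx,cgc\,y)=\varepsilon(g)^{-w}B_c(x,y),\qquad B_{c'}(x,y)=B_c(x,cc'y).
\end{equation}
The pairing is horizontal, so adjunction for $B_c$ preserves $A$.

\begin{lemma}\label{lem:forms}
The summands $U_i\otimes W_{i,s}$ are mutually orthogonal for $B_c$. On each of them $B_c$ is a tensor product of two symmetric forms. The central idempotents of $A$ are defined over a CM field, which can be chosen independently of $\lambda$ for large $\ell$.
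\end{lemma}

\begin{proof}
Pass to the Betti realization for which $c$ is complex conjugation. Distinct Hodge types are orthogonal for $B_c$. By regularity, $B_c$ is diagonal in a basis of Hodge lines.

The Hodge cocharacter normalizes $A$. So it fixes the central idempotents, and on each summand it is a tensor product of gradings of $U_i$ and $W_{i,s}$. The idempotents are therefore diagonal, and hence self-adjoint. Since adjunction preserves $\End(U_i)$, the form on the $i$th summand is a tensor product. Its factors are diagonal, and so symmetric.

The idempotents are self-adjoint for both $B_c$ and $B_{c'}$. By (\ref{eq:B}) they commute with $cc'$. The fixed field of all the products $cc'$ is the union of the CM fields. So the splitting field of the centre of $A$, over the field of definition of $M_s$, is CM.

This extension has degree at most $n!$. It is unramified at the primes of good reduction, even above $\ell$, because a crystalline representation with finite image is unramified. By Hermite's theorem only finitely many fields occur, and we take their compositum.
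\end{proof}

In particular $V_s$ is odd polarized, and (A1) applies to it. Suppose that it is automorphic over a CM field and that $\lambda$ is as in (A2). Over that field its Jordan--H\"older factors are distinct, and each satisfies $r^c\cong r^\vee\varepsilon^{-w}$. A nonzero isotropic subrepresentation would make one of them occur twice. Hence
\begin{equation}\label{eq:nondeg}
\text{$B_c$ is nondegenerate on every subrepresentation of $V_s$.}
\end{equation}
In particular $V_s$ is semisimple.

\subsection{Change of base field}

\begin{lemma}\label{lem:artin}
Let $L_0$ be the field of definition of $M_s$, and let $L'/L_0$ be a finite CM extension. Then $L(m,M_s/L')$ is finite and nonzero, and
\[
L(m,M_s/L')\ \sim\ L(m,M_s)^{[L':L_0]}.
\]
\end{lemma}

\begin{proof}
By (A1) there is a CM field $L''\supset L'$, Galois over $L_0$ with group $G$, over which $V_s$ is automorphic. Choose $\lambda$ by (A2). Let $C\subset G$ be cyclic, with fixed field $L_C$.

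By Clifford theory and regularity, each irreducible constituent of $V_s|_{G_{L_C}}$ is induced from a representation that is irreducible on $G_{L''}$. That representation is odd polarized by (\ref{eq:nondeg}), and automorphic by solvable descent \cite[Lemma 2.2.2]{BLGGT}. By Corollary~\ref{cor:harris}(a), the twists of $M_s/L_C$ by the characters of $C$ have finite nonzero values at $m$, all equal up to $\sim$. Their product gives
\[
L(m,M_s/L_C)\ \sim\ L(m,M_s/L'')^{1/|C|}.
\]
By Artin's induction theorem, every permutation character of $G$ is a rational combination of the characters ${\rm Ind}_C^G1$. Comparing degrees, we obtain $L(m,M_s/L')\sim L(m,M_s/L'')^{[L':L_0]/|G|}$. The same holds with $L_0$ in place of $L'$.
\end{proof}

\subsection{The tensor factors}
Choose a CM field $L$ over which $M_s$, $M_t$ and the central idempotents of $A$ are defined, and over which $V_s$ and $V_t$ are automorphic. To obtain automorphy of both, apply (A1) to $V_s\oplus(V_t\otimes\psi)$, where $\psi\psi^c=1$ and $\psi$ has large infinity type.

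Choose $\lambda$ as in (A2), with $\ell>\max(2n+2,w+1)$ unramified in $L$ and of good reduction for both fibres. Put $H=G_{L(\zeta_\ell)}$.

For large $\ell$, distinct constituents $r,r'$ of $V_s$ have nonisomorphic reductions on $H$. Otherwise $\bar r'\cong\bar r\otimes\theta$ for a power $\theta$ of $\bar\varepsilon$. Taking determinants in the polarizations gives $\theta^{2\dim r}=1$. But $r$ and $r'$ have different Hodge--Tate weights, so they are not isomorphic on any open subgroup. Hence at some fixed prime the $(2\dim r)$th powers of their Frobenius eigenvalues form different multisets, and these remain different modulo large $\ell$. We impose the same condition on $V_t$.

\begin{proposition}\label{prop:factors}
There are actions of $G_L$ on $U_i$, $W_{i,s}$ and $W_{i,t}$, de Rham above $\ell$, whose tensor products are the given actions on $V_s$ and $V_t$. Over some CM extension of $L$, all these representations correspond to blocks.
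\end{proposition}

\begin{proof}
We drop the index $i$, put $a=\dim U$, and write $W$ for $W_s$ or $W_t$.

\smallskip
\textbf{Lifting.} By Tate's theorem, $G_L\to{\rm Aut}(\End U)={\rm PGL}(U)$ lifts to a representation on $U$ that is unramified almost everywhere. This determines an action on $W$. Every $\ell$-adic character has an $a$th root up to a character of finite order, so we may assume that $\det U$ has finite order.

\smallskip
\textbf{Polarization.} Let $B_U$ be the first factor of $B_c$. By (\ref{eq:B}) there is a character $\mu$ of $G_L$ with $B_U(gx,cgc\,y)=\mu(g)B_U(x,y)$. Symmetry of $B_U$ gives $\mu^c=\mu$, so $\mu$ extends to $G_{L^+}$ with $\mu(c)=-1$. The form $B_U(x,cc'y)$ is the first factor of $B_{c'}$, and so it is symmetric too. This forces $\mu(cc')=1$. Thus $U$ is odd polarized, and likewise $W$. By (\ref{eq:nondeg}), both are orthogonal direct sums of irreducible odd polarized representations. These conclusions hold for every choice of the lift.

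\smallskip
\textbf{The places above $\ell$.} The Sen operator of $U\otimes W$ is semisimple with distinct integral eigenvalues. So at each embedding $\iota$ the Sen operator of $U$ is semisimple, with distinct eigenvalues in one coset $x_\iota+\Z$. Their sum is $0$, so $ax_\iota\in\Z$. As $\mu$ has finite order, we can take $x_{\iota c}=-x_\iota$.

There is an algebraic Hecke character with Hodge--Tate weights $ax_\iota$. Twisting by the inverse of an $a$th root of it, taken up to finite order, makes $U$ and $W$ Hodge--Tate. Their tensor product is crystalline, so locally each is a twist of a crystalline representation by a character \cite{DM}. That character is Hodge--Tate, and hence potentially crystalline. The weights lie in an interval of length at most $w$. So the constituents of $U$ and $W$ are potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}.

\smallskip
\textbf{Residual irreducibility.} Let $X\subset U$ and $Y\subset W$ be irreducible, and choose stable lattices in them. Write $X\otimes Y=\bigoplus_jr_j$. The $\bar r_j|_H$ are irreducible and distinct. So the tensor product lattice is the direct sum of its intersections with the $r_j$, and $\bar X\otimes\bar Y=\bigoplus_j\bar r_j$.

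Suppose that $X_1\subset\bar X$ is a nonzero proper $H$-submodule. Then $X_1\otimes\bar Y$ is the sum of some of the $\bar r_j$. Let $e$ be the projector onto the corresponding $r_j$. It is integral and $G_L$-equivariant. By Schur's lemma its partial trace over $Y$ is a scalar, namely $\dim X_1\dim Y/\dim X$, which is an $\ell$-adic unit. But the reduction of this partial trace has image in $X_1$, a contradiction. So $\bar X|_H$ is irreducible, and by symmetry so is $\bar Y|_H$.

\smallskip
The proposition now follows from (A3).
\end{proof}

\begin{lemma}\label{lem:interval}
At each embedding, $W_{i,s}$ and $W_{i,t}$ have the same Hodge--Tate weights, and these are consecutive integers.
\end{lemma}

\begin{proof}
The sheaf $\W_i=\Hom_A(U_i,\V_\lambda)$ on $S_L$ is a summand of $U_i^\vee\otimes\V_\lambda$, and so it is de Rham above $\ell$. Its fibres at $s$ and $t$ are $W_{i,s}$ and $W_{i,t}$.

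By \cite[Theorem 1.1]{DLLZ} there is a tensor functor $D_{\rm dR}$ from de Rham local systems to filtered algebraic bundles with regular connection satisfying Griffiths transversality. It is compatible with pullback and with smooth proper direct image. The ranks of the graded pieces of $D_{\rm dR}(\W_i)$ are constant, which proves the first assertion.

At each embedding, the Gauss--Manin connection of $\M$ is $\bigoplus_iD_{\rm dR}(U_i)\otimes D_{\rm dR}(\W_i)$. By the complex Riemann--Hilbert correspondence it is semisimple, and its endomorphism algebra has dimension $\dim A=\sum_i(\dim U_i)^2$. Hence each $D_{\rm dR}(\W_i)$ is irreducible. A missing weight between two of its weights would give, by transversality, a nonzero proper subconnection.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The assertion about periods follows from Theorem~\ref{thm:periods} with $k_0=K$. Indeed, for $s\in S_0(k)$,
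\[
c^+(M_s(m))\ \sim\ (2\pi i)^{mn[k:\Q]}\,c^+(M_s)\ \sim\ \big((2\pi i)^{mn[F:\Q]}D^{1/2}\big)^{\deg s}.
\]

By Proposition~\ref{prop:factors} and Lemma~\ref{lem:definite}, there is a CM field $L'\supset L$ over which all the $U_i$, $W_{i,s}$ and $W_{i,t}$ correspond to definite blocks. Fix $i$. Let $\sigma,\tau,\tau'$ be the blocks of $U_i$, $W_{i,s}(m)^\vee$ and $W_{i,t}(m)^\vee$. By Lemma~\ref{lem:interval}, $\tau_\infty=\tau'_\infty$. We claim that
\begin{equation}\label{eq:claim}
L(0,\sigma\times\tau^\vee)\ \sim\ L(0,\sigma\times\tau'^\vee).
\end{equation}

If $\tau$ has rank one, this is Corollary~\ref{cor:harris}(a). Otherwise we check the three hypotheses of Theorem~\ref{thm:RS}.
\begin{enumerate}
\item We have $w(\sigma)-w(\tau)=w-2m\le-2$.
\item At each embedding $W_{i,s}$ has two consecutive weights. If $U_i$ did too, then $U_i\otimes W_{i,s}$ would have a repeated weight.
\item Fix a weight of $U_i$. The corresponding weights of $U_i\otimes W_{i,s}$ are consecutive integers, and none equals $\lceil w/2\rceil$. So they all lie on one side of the gap.
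\end{enumerate}
This proves (\ref{eq:claim}).

The product of (\ref{eq:claim}) over $i$ gives $L(m,M_s/L')\sim L(m,M_t/L')$. By Lemma~\ref{lem:artin}, this says that
\[
L(m,M_s)^{1/\deg s}\ \sim\ L(m,M_t)^{1/\deg t}.
\]
The common class is $\Lambda$. \qed

\section{Comments on examples and on the hypotheses}\label{sec:comments}

\subsection{Deformations of Fermat hypersurfaces}
Let $N\ge d\ge3$, and consider
\[
X_t:\quad x_1^d+\dots+x_N^d=d\,t\,x_1\cdots x_d,\qquad t^d\neq1.
\]
The group $G=\{\zeta\in\mu_d^N:\zeta_1\cdots\zeta_d=1\}$ acts on $X_t$ over $K=\Q(\mu_d)$. For a character $\alpha$ of $G$, let $\M_\alpha$ be the $\alpha$-part of the primitive middle cohomology. It is conjugate self-dual by Poincar\'e duality. Its fibre at $0$ is a sum of motives of Jacobi sum Hecke characters, whose periods are monomials in $\pi$ and the numbers $\Gamma(j/d)$ \cite[I.7]{DMOS}.

Suppose that $\M_\alpha$ is regular and has a gap. Then Corollary~\ref{cor:cm} gives Deligne's relation for every totally real $t$ and every critical $m\ge N/2$. Moreover $L(m,M_{\alpha,t})$ is an algebraic multiple of such a monomial.

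For instance, let $d$ be an odd prime, let $N=d(e+1)$ with $e\ge d$, and let $\alpha(\zeta)=\zeta_{d+1}\cdots\zeta_N$. The characters of $\mu_d^N$ occurring at $t=0$ are $(j,\dots,j,1,\dots,1)$ for $0<j<d$, with $j$ repeated $d$ times. At the embedding indexed by $0<u<d$ their Hodge types satisfy
\[
p-q=(2\langle uj\rangle-d)+e(2u-d),
\]
where $\langle\,\cdot\,\rangle$ is the least positive residue modulo $d$. These numbers are distinct and have absolute value at least $2$. So the corollary applies to this family, of rank $d-1$.

\subsection{What is not proved}
Theorem~\ref{thm:main} holds up to $\Qb^\times$, whereas Deligne predicts rationality over the coefficient field. It does not cover the central value, and it needs the conjecture at one fibre as an input.

Theorem~\ref{thm:periods} and Deligne's conjecture predict the same constancy of $L$-values without regularity or self-duality, and at all algebraic points of $S$. Those hypotheses enter only in \S\S\ref{sec:RS}--\ref{sec:proof}, where they give access to automorphic forms.

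\end{document}
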